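\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{titlesec}
\titleformat{\section}{\large\bfseries\filcenter}{\thesection}{1em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{1em}{}

\newtheorem{defi}{Definition}[section]
\newtheorem{teo}[defi]{Theorem}
\newtheorem{pro}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{obs}[defi]{Observation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ekt}{\mathbb{E}(\kappa,\tau)}
\newcommand{\nil}{\mathrm{Nil}_3}
\newcommand{\slr}{\widetilde{SL_2}(\mathbb{R})}
\newcommand{\htr}{\mathbb{H}^2\times\mathbb{R}}
\newcommand{\str}{\mathbb{S}^2\times\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
{\Large\bf Elliptic Weingarten spheres in the $\Ekt$ spaces are rotational}
\end{center}
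\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every immersed sphere satisfying an elliptic Weingarten equation in a homogeneous space $\Ekt$ is rotational. This solves a problem posed by G\'alvez and Mira, who obtained the conclusion under a boundedness hypothesis that fails for some equations. Our result holds for a larger class of elliptic equations invariant under the orientation preserving isometries. In $\nil$, $\slr$ and $\htr$ we also determine, by a single inequality, which elliptic Weingarten equations admit a sphere.
\end{abstract}

\section{Introduction}

By a theorem of Hopf, the only immersed spheres of constant mean curvature (CMC) in $\R^3$ are the round ones. Hopf, Chern and Hartman--Wintner \cite{Hop,Che,HaWi} showed that the same is true for \emph{elliptic Weingarten surfaces}. These are the surfaces whose mean curvature $H$ and extrinsic curvature $K_e$ satisfy
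\begin{equation}\label{wein}
H=\phi(H^2-K_e),\qquad \phi\in C^\infty([0,\infty)),\qquad 4t\,\phi'(t)^2<1 .
\end{equation}

After the space forms, the most symmetric three-manifolds are the spaces $\Ekt$, namely $\htr$, $\str$, the Heisenberg space $\nil$, the space $\slr$ and the Berger spheres. Abresch and Rosenberg \cite{AbRo1,AbRo2} proved that their immersed CMC spheres are rotational, and Meeks, Mira, P\'erez and Ros \cite{MMPR} later classified the CMC spheres of all homogeneous three-manifolds. The corresponding question for \eqref{wein} is stated as Problem (P) in \cite{GaMi2}, where it is described as a well-known open problem:
\begin{quote}
\emph{Is every elliptic Weingarten sphere immersed in $\Ekt$ rotational?}
\end{quote}

The best answer that we know of is due to G\'alvez and Mira \cite{GaMi2}. To each equation they attach a \emph{canonical example}, the rotational solution that meets its axis orthogonally. They answer the question affirmatively \emph{provided that this example has bounded second fundamental form}. They verify the hypothesis for all equations \eqref{wein} in $\htr$. In the other spaces they verify it when $\phi$ lies between two positive constants, and for constant $K_e>0$ (a case settled for the product spaces in \cite{EGR}). They also show that it fails for some equations \eqref{wein} in $\str$. Thus Problem (P) was left open in $\nil$, $\slr$, $\str$ and the Berger spheres.

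In this paper we solve it in all the spaces, and for the following class of equations. Given a surface with unit normal $N$, we write $A$ for its shape operator and $A^\circ=A-H\,\mathrm{Id}$. The norm $|B|$ of a traceless symmetric endomorphism of a plane is its largest eigenvalue, so that $|A^\circ|^2=H^2-K_e$.

\begin{defi}\label{defphi}
Let $\Phi(N,B)$ be a smooth function of a unit tangent vector $N$ of $\Ekt$ and a traceless symmetric endomorphism $B$ of $N^\perp$. Assume that $\Phi$ is invariant under the orientation preserving isometries and that $|D_B\Phi|<1$. A smooth, connected, immersed, oriented surface is a \emph{$\Phi$-surface} if
\begin{equation}\label{eqphi}
H=\Phi(N,A^\circ).
\end{equation}
\end{defi}

The choice $\Phi=\phi(|B|^2)$ gives \eqref{wein}. Let $\nu=\langle N,\xi\rangle$ be the angle function, where $\xi$ is the vertical unit Killing field. The definition also includes the general Weingarten equations $H=\Phi(H^2-K_e,\nu^2)$ of \cite{GaMi2}, and the equations $H=\mathfrak h(\nu)$ of \cite{Bue} for smooth even $\mathfrak h$. Unlike these, it allows a dependence on the position of the principal directions with respect to $\xi$.

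Our main result is the following.

\begin{teo}\label{main}
Every $\Phi$-sphere immersed in $\Ekt$ is rotational, and for a given $\Phi$ any two of them are congruent. In particular, Problem (P) has an affirmative answer in every $\Ekt$ space.
\end{teo}

The proof starts from the method used by Bueno \cite{Bue}, after \cite{BGM}, for the equation $H=\mathfrak h(\nu)$. When no first integral is available, rotational solutions can still be described in a phase plane whose coordinates are the distance to the axis and the angle function. The description rests on the curve along which $\nu'=0$ and on a symmetry of that plane. We show that both tools survive for the fully nonlinear equation \eqref{eqphi}, although the phase system is then implicit and is defined only on part of the plane.

We then compare a $\Phi$-sphere $\Sigma$ with the canonical example by the index method of \cite{GaMi1,GaMi2}. That method requires a comparison surface tangent to every plane, and this is what may be missing when the canonical example becomes singular. The new point is that the missing surfaces are not needed. We cut the canonical example at a parallel where $|A^\circ|$ exceeds its maximum on $\Sigma$. For the remaining values of $\nu$ we use a frozen tensor, which need not come from any solution but is too large to agree with that of $\Sigma$.

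The phase plane also tells when the sphere exists. In \cite{Bue} this is ensured by a condition imposed at all values of $\nu$. For \eqref{wein}, one value of $\phi$ decides.

\begin{teo}\label{exist}
Let $\kappa\le0$. Equation \eqref{wein} admits an immersed sphere in $\Ekt$ if and only if
\begin{equation}\label{crit}
2\,\big|\phi(\tau^2-\kappa/4)\big|>\sqrt{-\kappa}.
\end{equation}
\end{teo}

For constant $\phi$ this is the familiar condition $4H^2+\kappa>0$. In $\nil$ it reads $\phi(\tau^2)\neq0$, whereas in $\R^3$ the condition is $\phi(0)\ne0$. Hence $\nil$ contains spheres for some equations with $\phi(0)=0$, and no spheres for some equations with $\phi(0)>0$.

The paper is organized as follows. Section \ref{s2} describes the spaces, their isometries and the local properties of $\Phi$-surfaces. In Section \ref{s3} we introduce the phase plane and determine how the canonical example can end. Theorem \ref{main} is proved in Section \ref{s4} and Theorem \ref{exist} in Section \ref{s5}. We do not use the main theorem of \cite{GaMi2}; the steps that follow that work are indicated where they occur.

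\section{Immersed $\Phi$-surfaces in the $\Ekt$ spaces}\label{s2}

\subsection{The spaces.}\label{spaces}
Fix $\kappa\neq4\tau^2$ and, without loss of generality, $\tau\ge0$. The space $\Ekt$ fibers over the simply connected surface $\mathbb M^2(\kappa)$ of curvature $\kappa$, and $\xi$ is tangent to the fibers; see \cite{Dan} and \cite[Section 2]{GaMi2}. In cylindrical coordinates around a fiber, which we call the \emph{axis}, the metric is
\begin{equation}\label{metric}
\lambda^2(dx^2+x^2d\vartheta^2)+(dz+\tau\lambda x^2d\vartheta)^2,\qquad \lambda=\frac{4}{4+\kappa x^2},\qquad 0\le x<x_\infty,
\end{equation}
and $\xi=\partial_z$. Here $x_\infty=2/\sqrt{-\kappa}$ if $\kappa<0$, and $x_\infty=\infty$ otherwise. For $\kappa\le0$ the coordinates are global. For $\kappa>0$ they miss the \emph{antipodal fiber}, and $z$ is periodic if $\tau>0$.

The \emph{rotations} are generated by $K=\partial_\vartheta$. In $\str$ they also fix the antipodal fiber. In a Berger sphere $\{|w_1|^2+|w_2|^2=1\}\subset\mathbb C^2$ they are the maps $(w_1,w_2)\mapsto(w_1,e^{i\vartheta}w_2)$, so the antipodal fiber is a free orbit.

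Let $\G_0$ be the identity component of the isometry group. It preserves $\xi$ and acts transitively on the unit vectors $N$ with a given value of $\nu=\langle N,\xi\rangle$. The stabilizer of $N$ is trivial if $|\nu|<1$, and consists of the rotations about the fiber tangent to $N$ if $|\nu|=1$. The half-turns about horizontal geodesics, such as $(x,\vartheta,z)\mapsto(x,-\vartheta,-z)$, are orientation preserving isometries that reverse $\xi$.

\subsection{Ellipticity and tangency.}
We use the convention $A=-\nabla N$, and write \eqref{eqphi} as
\[
W(N,A):=\tfrac12\tr A-\Phi(N,A^\circ)=0 .
\]
If $E\ge0$ then $\frac12\tr E\ge|E^\circ|$. Therefore
\begin{equation}\label{ell}
D_AW(E)>0\qquad\text{for every } E\ge0,\ E\neq0 .
\end{equation}

Let $T=\xi-\nu N$, and let $J$ be the rotation by $\pi/2$ in $N^\perp$. Where $|\nu|<1$ we call $(T,JT)/|T|$ the \emph{adapted frame}. By invariance, $W$ depends only on $\nu$ and on the matrix of $A$ in this frame. A half-turn changes the sign of $\nu$ and of both vectors of the frame, so it does not change that matrix.

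\begin{lem}\label{tang}
Let two $\Phi$-surfaces have the same unit normal at a common point, and write them there as graphs $u,u_0$ in local coordinates $X=(X_1,X_2)$. Then either $u=u_0$ near $X=0$, or the first nonzero Taylor term of $u-u_0$ is, after a linear change of $X$, equal to $\mathrm{Re}\,(X_1+iX_2)^k$ for some $k\ge2$.
\end{lem}

\begin{proof}
By \eqref{ell}, $u-u_0$ solves a homogeneous linear elliptic equation with smooth coefficients. By strong unique continuation \cite{Aro}, it either vanishes near $0$ or has a first nonzero Taylor term. This term is annihilated by the principal part of the equation at $0$, which a linear change turns into the Laplacian.
\end{proof}

\subsection{Existence of radial solutions.}
Put $\alpha=\Phi(\xi,0)$. For the equations of \cite{GaMi2}, the next result is proved there.

\begin{pro}\label{radial}
There is a smooth rotational $\Phi$-surface $z=u(x)$, $0\le x<\delta$, with upward normal. At the point where it meets the axis, $A=\alpha\,\mathrm{Id}$.
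\end{pro}

\begin{proof}
In the coordinates $X=(x\cos\vartheta,x\sin\vartheta)$, the equation for an upward graph has the form $F(X,Du,D^2u)=0$. It is elliptic and invariant under rotations, and $F(0,0,\alpha\,\mathrm{Id})=0$. For $u(X)=\delta^2w(X/\delta)$ it becomes $F(\delta X,\delta Dw,D^2w)=0$ on the unit disk.

When $\delta=0$ we have the solution $w=\alpha|X|^2/2$, and the linearized Dirichlet problem is invertible in $C^{2,1/2}$. The implicit function theorem gives, for small $\delta>0$, a unique nearby solution with the same boundary values. It is radial by uniqueness and smooth by elliptic regularity. On the axis it is umbilic by symmetry, so $H=\alpha$ there.
\end{proof}

\section{Rotational $\Phi$-surfaces}\label{s3}

\subsection{Basic formulas.}\label{basic}
Consider the positive orthonormal frame
\[
E_1=\lambda^{-1}\partial_x,\qquad E_2=(\lambda x)^{-1}(\partial_\vartheta-\tau\lambda x^2\partial_z),\qquad \xi .
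\]
Define $\beta\in[0,\pi/2)$ by $\tan\beta=\tau x$. Then $K=Ve_2$, where
\[
V=\frac{\lambda x}{\cos\beta},\qquad e_2=\cos\beta\,E_2+\sin\beta\,\xi .
\]
The fields $E_1$ and $Z=-\sin\beta\,E_2+\cos\beta\,\xi$ are orthogonal to the orbits, and the quotient metric is $\lambda^2dx^2+\cos^2\beta\,dz^2$. We will need the functions
\begin{equation}\label{mmu}
m:=\frac{E_1(V)}{V}=\frac{1+(2\tau^2-\kappa/4)x^2}{x(1+\tau^2x^2)},\qquad
\mu:=E_1(\beta)=\frac{\tau(1+\kappa x^2/4)}{1+\tau^2x^2}.
\end{equation}
They satisfy $\mu+m\tan\beta=2\tau$.

Parametrize the profile of a rotational surface by arc length $s$ in the quotient metric. For a suitable angle $\theta(s)$, its lifted unit tangent and the unit normal are
\[
e_1=\cos\theta\,E_1+\sin\theta\,Z,\qquad N=-\sin\theta\,E_1+\cos\theta\,Z .
\]
Thus $Je_1=e_2$ and
\begin{equation}\label{nuT}
\nu=\cos\theta\cos\beta,\qquad T=t_1e_1+t_2e_2,\qquad t_1=\sin\theta\cos\beta,\qquad t_2=\sin\beta .
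\end{equation}
In the basis $(e_1,e_2)$ we have
\begin{equation}\label{shape}
A=\begin{pmatrix}p&b\\ b&q\end{pmatrix},\qquad
p=\theta'-\mu\tan\beta\sin\theta,\qquad q=m\sin\theta,\qquad b=\mu-\tau .
\end{equation}
Indeed, $p$ is the geodesic curvature of the profile in the quotient metric, and $q=-N(\log V)$. Since $K$ is a Killing field,
\[
b=V^{-1}\langle\nabla_{e_1}K,N\rangle=(2V)^{-1}dK^\flat(E_1,Z).
\]
From $K^\flat=V^2d\vartheta+\tau\lambda x^2dz$ and $E_1(\lambda x^2)=2\lambda x$ we get $b=\tau-m\tan\beta=\mu-\tau$.

Differentiating $\nu$ and using \eqref{shape}, we obtain
\begin{equation}\label{nuprime}
\nu'=-pt_1-\mu t_2,\qquad AT=\tau JT-\nu'e_1 .
\end{equation}

Remove from $\Ekt$ the zeros of $K$, and let $O$ be the quotient by the rotations. It is a smooth Riemannian surface. In a Berger sphere it contains a point $o$ that represents the antipodal fiber. The quantities $\nu,t_1,t_2,b,q$ are smooth functions on the unit tangent bundle of $O$. By \eqref{ell}, $W$ has positive derivative with respect to $p$. So \eqref{eqphi} is equivalent to a second order ODE
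\begin{equation}\label{ode}
p=\mathcal F(\text{point},\text{unit tangent}),
\end{equation}
where $\mathcal F$ is smooth on an open subset $\mathcal O$ of that bundle. This subset may be proper, which is the source of the singular examples. However, the continuity of $W$ gives:
\begin{equation}\label{closed}
\text{a limit of points of $\mathcal O$ along which $\mathcal F$ is bounded belongs to $\mathcal O$.}
\end{equation}

\subsection{The phase plane.}
Following \cite{Bue}, put $y=\nu$. For $\varepsilon=\pm1$, let $\Theta_\varepsilon$ be the set
\[
\{(x,y):\ 0<x<x_\infty,\ y^2(1+\tau^2x^2)<1\},
\]
on which we take $\sin\theta=\varepsilon\sqrt{1-y^2(1+\tau^2x^2)}$. Where $\sin\theta\neq0$, equation \eqref{ode} becomes an autonomous system
\begin{equation}\label{system}
x'=\lambda^{-1}\sqrt{1+\tau^2x^2}\;y,\qquad y'=G_\varepsilon(x,y),
\end{equation}
with $G_\varepsilon$ smooth on an open subset of $\Theta_\varepsilon$. The half-turn $(x,\vartheta,z)\mapsto(x,-\vartheta,-z)$ sends an orbit $(x(s),y(s))$ to the orbit $(x(-s),-y(-s))$ of the same phase plane. Hence $G_\varepsilon$ is even in $y$.

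\subsection{The structure of $\Gamma_\varepsilon$.}
Let $\Gamma_\varepsilon=\{G_\varepsilon=0\}$. We have no formula for this set, but we can determine the direction in which the orbits cross it.

\begin{pro}\label{gamma}
At every point of $\Gamma_\varepsilon$ we have $\partial_xG_\varepsilon<0$.
\end{pro}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $e_1$, and put $C=A+(\nu'/t_1)\Pi$. By \eqref{nuprime}, $CT=\tau JT$. So in the adapted frame
\begin{equation}\label{split}
A=C(k)-\frac{G_\varepsilon}{t_1}\,\Pi,\qquad C(k)=\begin{pmatrix}0&\tau\\ \tau&k\end{pmatrix},
\end{equation}
for some number $k$. The identity $\langle Ce_2,e_2\rangle=q$ reads $2\tau t_1t_2+kt_1^2=(1-y^2)q$. Therefore
\begin{equation}\label{k}
k=\frac{(1-y^2)(1-\kappa x^2/4)-2\tau^2x^2y^2}{x\sin\theta},\qquad
\partial_xk=-\frac{(1-y^2)^2(1+\kappa x^2/4)}{x^2\sin^3\theta}.
\end{equation}
In particular $t_1\partial_xk<0$.

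Now insert \eqref{split} in $W=0$ and differentiate with respect to $x$, keeping $y$ fixed. At a point where $G_\varepsilon=0$ we get
\[
D_AW(\Pi)\,\partial_xG_\varepsilon=t_1\,\partial_xk\;D_AW\begin{pmatrix}0&0\\0&1\end{pmatrix}.
\]
Both values of $D_AW$ are positive by \eqref{ell}.
\end{proof}

As in \cite{Bue}, the symmetry of the phase plane has the following consequence.

\begin{pro}\label{center}
No orbit contained in $\{y>0\}$ converges to an equilibrium of \eqref{system}.
\end{pro}

\begin{proof}
An equilibrium lies on $\Gamma_\varepsilon\cap\{y=0\}$. There $\partial_yG_\varepsilon=0$ and $\partial_xG_\varepsilon<0$. After rescaling $y$, the linearized system is a rotation with nonzero speed. Hence the polar angle about the equilibrium has derivative bounded away from zero nearby. An orbit converging to the equilibrium must therefore cross $y=0$.
\end{proof}

\subsection{The canonical cap.}
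Continue the surface of Proposition \ref{radial} by means of \eqref{ode}, starting with $s=0$ on the axis. Let $[0,s_*)$ be the largest interval on which the solution exists and satisfies $\nu>0$ and $x<x_\infty$. We call the resulting surface $S^+$ the \emph{canonical cap}. On it, $x$ increases to a limit $x_*\le x_\infty$.

If $\alpha=\tau=0$, we take the radial solution to be horizontal. Then $S^+$ is a totally geodesic slice $z=\mathrm{const}$, up to the antipodal point if $\kappa>0$.

\begin{pro}\label{mono}
Unless $\alpha=\tau=0$, we have $\nu'<0$ on $(0,s_*)$.
\end{pro}

\begin{proof}
By \eqref{shape} and \eqref{nuprime}, $\nu'=-(\alpha^2+\tau^2)s+o(s)$ as $s\to0$. Suppose that $\nu'$ has a first zero $s_1>0$. Then $\nu''(s_1)\ge0$.

We claim that $t_1\neq0$ at $s_1$. Otherwise $\nu'(s_1)=-\mu t_2<0$ if $\tau>0$, and $\nu(s_1)=1$ if $\tau=0$; both are impossible. So at $s_1$ the orbit lies on some $\Gamma_\varepsilon$. Proposition \ref{gamma} gives $\nu''(s_1)=x'\,\partial_xG_\varepsilon<0$, a contradiction.
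\end{proof}

For the equations of \cite{GaMi2}, this monotonicity and the description of the bounded case in the next result were obtained there.

\begin{pro}\label{three}
At least one of the following holds.
\begin{itemize}
\item[1.] $S^+$ is one half of an immersed rotational $\Phi$-sphere, which is invariant under a half-turn. Along its profile $\nu$ goes from $1$ to $-1$, and $\nu'<0$ except at the two poles.
\item[2.] Either $\kappa\le0$ and $x_*=x_\infty$, so that $S^+$ is an entire graph, or the space is $\str$ and $\alpha=0$.
\item[3.] $|A^\circ|$ is unbounded on $S^+$.
\end{itemize}
\end{pro}

\begin{proof}
Assume that Items 2 and 3 fail. Then Proposition \ref{mono} applies, and $A$ is bounded by \eqref{eqphi}.

In $\str$ we have $x_*<\infty$. Indeed, $m\to-\infty$ as $x\to\infty$, so the boundedness of $q$ would force $\nu\to1$, while $\nu$ is decreasing. Thus either $x_*<x_\infty$, or the space is a Berger sphere and the profile converges to $o$.

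\smallskip
\noindent\textbf{Claim.} $s_*<\infty$.

Suppose that $s_*=\infty$. A unit speed curve of bounded curvature cannot converge to a point in infinite time, so $x_*<x_\infty$. Since $\nu$ is monotone, the first equation in \eqref{system} gives $\nu\to0$. The orbit therefore converges to $(x_*,0)$ in one of the planes $\Theta_\varepsilon$. By \eqref{closed} this point is in the domain of the system, so it is an equilibrium. This contradicts Proposition \ref{center} and proves the claim.

\smallskip
The profile now has finite length and bounded curvature, so its position and tangent converge in $O$. By \eqref{closed} the solution extends beyond $s_*$. We have $\nu(s_*)=0$: this follows from maximality if $x_*<x_\infty$, and from $\cos\beta\to0$ at $o$.

Moreover $\nu'(s_*)<0$. If $x_*<x_\infty$, this is because an equilibrium is not reached in finite time. At $o$ we have $t_1=0$ and $t_2=1$, and \eqref{nuprime} gives $\nu'(s_*)=-\kappa/(4\tau)$.

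At a point of the parallel $s=s_*$, the normal $N$ is tangent to a horizontal geodesic that meets the axis. The half-turn about this geodesic normalizes the rotations, fixes $N$ and reverses $e_1$. By uniqueness for \eqref{ode}, it preserves the extended surface and acts on the profile as $s\mapsto2s_*-s$. So $S^+$ and its image close up to the smooth sphere of Item 1.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

Let $\Sigma$ be an immersed $\Phi$-sphere. We will prove that $\Sigma$ is either a slice of $\str$ or congruent to the sphere in Item 1 of Proposition \ref{three}.

\subsection{The comparison tensor.}
Assume in this subsection that $(\alpha,\tau)\neq(0,0)$. If Item 1 holds, let $S$ be the sphere that it provides. Otherwise let $S=S^+\sqcup S^-$, where $S^-$ is the image of $S^+$ under $(x,\vartheta,z)\mapsto(x,-\vartheta,-z)$. The range $I$ of $\nu$ on $S$ is relatively open in $[-1,1]$, and each value in $I$ is attained on exactly one orbit of the rotations.

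By Section \ref{spaces}, for each unit vector $N$ with $\nu\in I$ there is exactly one surface $S_N=g(S)$, $g\in\G_0$, having $N$ as a normal vector. Let $\mathcal S(N)$ be the traceless shape operator of $S_N$ at the corresponding point.

The field $\mathcal S$ is smooth, because the map $(g,P)\mapsto dg(N_P)$ from $\G_0\times S$ to the unit tangent bundle is a submersion. Away from the poles this follows from $\nu'\neq0$. At a pole, the covariant derivative of $N\mp\xi$ along $S$ has the form $-\alpha\,\mathrm{Id}\pm\tau J$, which is invertible.

For $|\nu|<1$, the matrix of $\mathcal S(N)$ in the adapted frame depends only on $\nu$. We denote it by $M(\nu)$. Since $S$ is invariant under a half-turn,
\begin{equation}\label{even}
M(-\nu)=M(\nu).
\end{equation}

On the open set $\{\nu\in I\}\subset\Sigma$ we define
\[
\sigma=A^\circ-\mathcal S(N).
\]
Where $\sigma\neq0$, the eigenline of its positive eigenvalue is a continuous line field. The next lemma is the local argument of \cite{GaMi1}. We include the proof because we apply it to a family that need not contain a surface tangent to every plane.

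\begin{lem}\label{index}
Let $\Omega$ be a connected open subset of $\{\nu\in I\}$. Then either $\sigma\equiv0$ on $\Omega$ and $\Sigma$ coincides with $S_{N(P)}$ near every $P\in\Omega$, or the zeros of $\sigma$ in $\Omega$ are isolated and the line field has negative index at each of them.
\end{lem}

\begin{proof}
Let $\sigma(P)=0$. By \eqref{eqphi}, $\Sigma$ and $S_{N(P)}$ have the same shape operator at $P$. Write them as graphs $u,u_0$ in normal coordinates. If $u=u_0$ near $P$, then $\sigma$ vanishes near $P$. Otherwise Lemma \ref{tang} gives a first Taylor term $Q$ of $u-u_0$, of degree $k\ge3$.

Let $\Psi(X,v,Dv)$ be the Hessian at $X$ of the surface $S_N$ whose graph has the $1$-jet $(X,v,Dv)$. The function $\Psi$ is smooth, and $D^2u_0=\Psi(X,u_0,Du_0)$. Up to a positive factor, the difference between the second fundamental forms of $\Sigma$ and of its tangent surface $S_N$ is
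\[
D^2u-\Psi(X,u,Du)=D^2(u-u_0)+O\big(|u-u_0|+|Du-Du_0|\big)=D^2Q+O(|X|^{k-1}).
\]
The form $D^2Q$ is homogeneous of degree $k-2$ and indefinite for $X\neq0$, and its null lines have index $-(k-2)/2$. So the difference above is indefinite on a punctured neighborhood of $P$, and its null lines have that index. An eigenline of an indefinite form is never null, so it has the same index. Thus $P$ is an isolated zero of $\sigma$, of negative index.

We have shown that each zero of $\sigma$ is either isolated or interior to the zero set. The interior of the zero set is therefore open and closed in $\Omega$, and the lemma follows.
\end{proof}

\subsection{The cap closes up.}
Assume that Item 1 holds. Then $\sigma$ is defined on all of $\Sigma$. By the Poincar\'e--Hopf theorem, the indices of a line field on a sphere add up to $2$. Lemma \ref{index} therefore gives $\sigma\equiv0$, and $S_{N(P)}$ is locally independent of $P$. So it is a fixed surface $g(S)$.

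Sending $P$ to the point of $g(S)$ with normal $N(P)$ defines a local diffeomorphism between spheres, hence a diffeomorphism. Thus $\Sigma=g(S)$.

\subsection{The cap has unbounded curvature.}
Assume that Item 3 holds. We show that $\Sigma$ cannot exist. Since $\Sigma$ is compact, there is $y_0\in I\cap(0,1)$ with
\begin{equation}\label{cut}
|M(y_0)|>\max_\Sigma|A^\circ| .
\end{equation}
Note that $I$ contains every $y\in[-1,1]$ with $|y|\ge y_0$, and that the adapted frame is defined wherever $|\nu|\le y_0$. Consider on $\Sigma$ the traceless symmetric tensor
\[
\widetilde\sigma=
\begin{cases}
A^\circ-\mathcal S(N)&\text{where }|\nu|\ge y_0,\\[2pt]
A^\circ-M(y_0)\quad\text{in the adapted frame}&\text{where }|\nu|\le y_0 .
\end{cases}
\]
It is continuous by \eqref{even}. By \eqref{cut}, it has no zeros in $\{|\nu|\le y_0\}$.

Let $\Omega$ be a component of $\{|\nu|>y_0\}$. We claim that $\sigma\not\equiv0$ on $\Omega$. If $\Omega\ne\Sigma$, this holds because $\sigma\neq0$ on $\partial\Omega$. If $\Omega=\Sigma$ and $\sigma\equiv0$, then $\Sigma$ is locally a copy of $S^+$ or $S^-$. By Proposition \ref{mono}, $|\nu|$ would have no local minimum on $\Sigma$, which is absurd.

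By Lemma \ref{index}, $\widetilde\sigma$ has finitely many zeros, and its line field has negative index at all of them. This contradicts the Poincar\'e--Hopf theorem.

\subsection{The cap is an entire graph.}
Assume that Item 2 holds. In $\str$ the slices are $\Phi$-surfaces with either orientation. At a maximum of $z$, the sphere $\Sigma$ touches a slice from one side. By Lemma \ref{tang}, the set where the maximum is attained is open. So $\Sigma$ is a slice.

Now let $\kappa\le0$. We show that $\Sigma$ cannot exist. Write $S^+$ as $z=u(x)$, and put $f=z-u(x)$ and $n=\nabla f/|\nabla f|$. The level sets of $f$, oriented by $n$, are $\Phi$-surfaces.

The space is diffeomorphic to $\R^3$, so $n$ is the third vector of a global positive orthonormal frame. Written in this frame, $N$ is a map $\mathcal N:\Sigma\to\mathbb S^2$, and $T\Sigma\cong\mathcal N^*T\mathbb S^2$. Hence $\deg\mathcal N=\chi(\Sigma)/2=1$.

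The preimages of the north pole are the points at which $\Sigma$ is tangent to a level set of $f$ with the same orientation. Near such a point the two surfaces do not coincide. Otherwise, by Lemma \ref{tang} and connectedness, the compact surface $\Sigma$ would be immersed in an entire graph. So Lemma \ref{tang} shows that the point is an isolated critical point of $f|_\Sigma$, of index $1-k<0$.

The gradient of $f|_\Sigma$ is a positive multiple of the pullback by $\mathcal N$ of the gradient of the height function of $\mathbb S^2$. The latter has index $1$ at the north pole. So $1-k$ is the local degree of $\mathcal N$. Adding over all preimages gives $\deg\mathcal N\le0$, a contradiction.

\smallskip
The three alternatives of Proposition \ref{three} have been covered, and Theorem \ref{main} is proved. \qed

\section{Proof of Theorem \ref{exist}}\label{s5}

Let $\kappa\le0$ and $k_0=\sqrt{-\kappa}$, and consider equation \eqref{wein}. By Section \ref{s4}, an immersed sphere exists if and only if Item 1 of Proposition \ref{three} holds.

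\subsection{Absence of singularities.}
We first prove that $A$ is bounded on $S^+$ if $x_*<x_\infty$. It follows that exactly one of Items 1 and 2 holds.

Fix $s_1\in(0,s_*)$. On $[s_1,s_*)$ the variable $x$ stays in a compact subinterval of $(0,x_\infty)$. So $b$, $q$, $E_1(m)$ and $\mu\tan\beta$ are bounded there, and by \eqref{mmu} $m$ is bounded below by a positive constant.

Suppose that $p$ is unbounded. Changing the signs of $\theta$, $p$, $q$ and $\phi$ preserves both \eqref{shape} and \eqref{wein}. So we may assume that $p(s_j)\to+\infty$ along some sequence.

The principal curvatures are $\kappa_\pm=\phi(t^2)\pm t$, where $t=|A^\circ|$. By ellipticity, $\phi(t^2)-t$ is strictly decreasing. Let $a\geq-\infty$ be its limit as $t\to\infty$. Then $q\ge\kappa_->a$ everywhere. Along $s_j$ we have $t\to\infty$ and $q-\kappa_-\to0$. Hence $a$ is finite and
\begin{equation}\label{qa}
q(s_j)\longrightarrow a .
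\end{equation}

On the other hand, if $q$ is close to $a$, so is $\kappa_-$. Then $t$ is large, and so is $p=2\kappa_-+2t-q$. By \eqref{shape},
\[
q'=\cos\theta\,\Big(E_1(m)\sin\theta+m\,(p+\mu\tan\beta\sin\theta)\Big),
\]
and $\cos\theta>0$. So there is $\eta>0$ such that, on $[s_1,s_*)$, $q'>0$ whenever $q<a+\eta$. Therefore $q\ge\min\{q(s_1),a+\eta\}>a$ on this interval, which contradicts \eqref{qa}.

\subsection{The existence criterion.}
With $C(k)$ as in \eqref{split}, put
\[
\psi(k)=W(C(k))=\frac k2-\phi\Big(\tau^2+\frac{k^2}{4}\Big).
\]
By \eqref{ell}, $\psi$ is strictly increasing. So \eqref{crit} fails if and only if $\psi$ has a zero in $[-k_0,k_0]$.

Suppose that $S^+$ is an entire graph. Then $s_*=\infty$. Since $|\theta|<\pi/2$, there is a sequence $s_j\to\infty$ along which $\theta'\to0$ and $\sin\theta$ converges. As $x\to x_\infty$, \eqref{mmu} gives $m\to k_0$, $\mu\to0$ and $\mu\tan\beta\to0$. By \eqref{shape},
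\begin{equation}\label{limit}
A(s_j)\longrightarrow\begin{pmatrix}0&-\tau\\-\tau&k\end{pmatrix}\qquad\text{for some } k\in[-k_0,k_0].
\end{equation}
Thus $\psi(k)=0$, and \eqref{crit} fails.

Suppose now that $S^+$ closes up. At $s=s_*$ we have $y=0$, $\sin\theta=\varepsilon\in\{\pm1\}$ and $G_\varepsilon<0$. By \eqref{k},
\[
\varepsilon k=\frac1{x_*}+\frac{k_0^2x_*}{4}>k_0 .
\]
By \eqref{split}, $\varepsilon(A-C(k))$ is a positive multiple of $\Pi$. Hence $\varepsilon\psi(k)<\varepsilon W(A)=0$. Since $\psi$ is increasing, it has no zero in $[-k_0,k_0]$, and \eqref{crit} holds.

This proves Theorem \ref{exist}. \qed

\begin{obs}\rm
Singular caps do occur in $\nil$ and $\slr$ for the equations $H=\Phi(H^2-K_e,\nu^2)$. For $\htr$, examples are given in \cite{GaMi2}.

By Theorem \ref{exist}, the canonical cap of the equation $K_e=1$, that is $\phi(t)=\sqrt{1+t}$, reaches $\nu=1/2$ at some radius $x_1$. Choose a smooth even function $c\ge0$ on $[-1,1]$ that vanishes for $|\nu|\ge1/2$ and satisfies $c(0)>\sup_{x\ge x_1}m$. Consider the equation
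\[
H=c(\nu)+\sqrt{1+H^2-K_e}.
\]
Its solutions have $K_e\ge1$ and principal curvatures greater than $c(\nu)$. Its cap agrees with the previous one up to $x_1$. The cap cannot reach $\nu=0$, because there $q\le m<c(0)$. It is not an entire graph either, because the derivation of \eqref{limit} does not depend on the equation and gives $K_e\to-\tau^2$ along a sequence.

So Item 3 of Proposition \ref{three} holds. The theorem of \cite{GaMi2} does not apply to this equation, while Section \ref{s4} shows that it admits no immersed sphere.
\end{obs}

\end{document}
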